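\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\x}{\mathbf{x}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\bv}{\mathbf{b}}
\newcommand{\uv}{\mathbf{u}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\Hm}{\mathbf{H}}
\newcommand{\bmu}{\bm{\mu}}
\newcommand{\eps}{\varepsilon}

\title{Private Learning of Halfspaces in Polynomial Time\\ with Nearly Linear Sample Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Data in $d$ dimensions that are linearly separable with margin $\rho$ can be classified under differential privacy with $O(d\log(2/\rho)/\eps)$ errors, by a mechanism that takes exponential time. For algorithms that are polynomial in $d$ and $\log(1/\rho)$, the best bound known to us is quadratic in $d$. We close this gap up to logarithmic factors. We give a polynomial-time $(\eps,\delta)$-private algorithm that makes $\tilde O(d\log(2/\rho)/\eps)$ errors, and its dependence on $d$ and $\eps$ is optimal. The algorithm converts a distance weighted objective into a Gaussian posterior, whose prior depends on the design, and releases only draws from that posterior. The classifier is a decision list built from these draws. We also obtain (1) a sample size of $\tilde O(d\log(2/\rho)/(\alpha\eps))$ for population error $\alpha$, (2) a polynomial-time learner on integer grids that matches the exponential mechanism up to logarithmic factors, and (3) a learner that returns a single halfspace and still has sample size nearly linear in $d$.
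\end{abstract}

\section{Introduction}
\label{intro}

Linear classifiers are often trained on records that are both high-dimensional and confidential. Differential privacy \citep{dwork2006} protects such records by requiring that no single one has much effect on the distribution of the output. Some accuracy must be given up in return, even when the two classes are perfectly separable. For data in $d$ dimensions with margin $\rho$, the exponential mechanism \citep{mcsherry2007,klnrs2011} on a net of the unit sphere misclassifies $O(d\log(2/\rho)/\eps)$ records. The net, however, has size exponential in $d$.

Without privacy a separating hyperplane is found by linear programming, in time polynomial in $d$ and $\log(1/\rho)$. It has been difficult to have this efficiency and the above accuracy together. Private large-margin methods \citep{nguyen2020} have error polynomial in $1/\rho$. The learners of \citet{beimel2019} and \citet{kaplan2020} depend very mildly on the precision of the data, but take time exponential in $d$. \citet{kaplan2025} gave a polynomial-time algorithm with $\tilde O(d^5\log^{3/2}(1/\rho)/\eps)$ errors, based on a private rescaled perceptron. \citet{ene2025} reduced this to $\tilde O(d^2\log^{1/2}(1/\rho)/\eps)$. To our knowledge this is the best published bound, and it has remained open whether a polynomial-time learner can be linear in the dimension.

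Our approach to this question comes from Distance Weighted Discrimination (DWD) \citep{marron2007}. \citet{lock2020} exponentiated the DWD objective to obtain a posterior distribution, and then factored this posterior into a likelihood and a prior. The prior depends on the design, so that unlabeled observations help to determine the fit. The normal approximation to the posterior has a precision matrix in which observations are weighted by an inverse power of their distance from the hyperplane. That article does not consider privacy. We apply the same construction to a quadratic distance weighted objective. The resulting posterior adapts to the geometry of the data, and draws from it can be released although the geometry itself stays hidden. Private rescaled perceptrons, in contrast, publish each change of geometry.

We show that this gives a polynomial-time private learner with $\tilde O(d\log(2/\rho)/\eps)$ errors. Up to logarithmic factors, the bound matches the exponential mechanism, and it improves on \citet{ene2025} by a factor of $d/\log^{1/2}(1/\rho)$. Our classifier is a decision list of linear scores, whereas theirs is a single halfspace. We complement the main result in three ways:
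\begin{enumerate}
\item A standard argument shows that order $d/\eps$ errors are unavoidable for any classifier and any running time.
\item The bound transfers to the population error. For halfspaces on the grid $\{-X,\ldots,X\}^d$ it gives sample size $\tilde O(d^2\log(2X)/(\alpha\eps))$ for error $\alpha$.
\item A single posterior draw gives a single halfspace with sample size nearly linear in $d$, at the price of higher powers of $\log(1/\rho)$ and $1/\alpha$.
\end{enumerate}

Several ingredients are adapted from earlier work. Posterior sampling as a privacy mechanism goes back to \citet{mcsherry2007}; see also \citet{wang2015}. Removal of high-leverage points, and decision lists of linear scores, appear in \citet{blum1998}. Filtering by leverage or residual before adding Gaussian noise with a hidden covariance is due to \citet{brown2023}, \citet{kuditipudi2023} and \citet{brown2024}. Our inner iteration raises least squares targets as in \citet{ho1965}, and rescales constraints in the spirit of \citet{chubanov2015}. Our outer iteration uses the reweighting of \citet{clarkson1995}. The privacy analysis draws on the sparse vector technique and on per-record accounting \citep{gupta2010,feldman2021,kaplan2021,cohen2023}. It upgrades a one-sided guarantee by subsampling, as do \citet{klnrs2011} and \citet{ghazi2024}. The main new step is an accounting scheme in which the cost to each record is itself a hidden function of all the other records.

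Section~\ref{context} gives notation and Section~\ref{main} states the main result. The posterior is introduced in Section~\ref{model}, and Sections~\ref{simulation} and~\ref{combine} describe how draws are generated and combined. Section~\ref{extensions} gives the extensions. Proofs are in Appendix~\ref{proofs}, and the full learner is listed in Appendix~\ref{alg}.

\section{Framework and notation}
\label{context}

Vectors and matrices are set in bold, $\|\cdot\|$ is the Euclidean norm, and $\|\w\|_{\Hm}^2=\w^T\Hm\w$. Logarithms are natural unless a base is shown.

The data are $n\geq 2$ records $(\x_i,y_i)$ with $\x_i\in\mathbb{R}^d$, $\|\x_i\|\le 1$ and $y_i\in\{-1,1\}$. Let $\av_i=y_i\x_i$. The data have \emph{margin} $\rho\in(0,1]$ if some unit vector $\w_*$ satisfies $\av_i^T\w_*\geq\rho$ for all $i$. An algorithm is \emph{$(\eps,\delta)$-private} if its output distributions $P_1,P_2$ on any two datasets that differ in one record satisfy $P_1(E)\le e^{\eps}P_2(E)+\delta$ for every event $E$. This is required whether or not the datasets are separable.

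We take $\eps\in(0,1]$, $\delta\in(0,1)$ and a failure probability $\eta\in(0,1)$, and write
\[
L=\lfloor\log_2(1/\rho)\rfloor+1,\qquad \chi=\log\frac{2nL}{\delta\eta}.
\]
Constants in $O(\cdot)$ are absolute, and $\tilde O(\cdot)$ hides powers of $\chi$ and $\log d$. Running time counts operations on real numbers, including Bernoulli and normal draws.

\section{Private linear discrimination}
\label{main}

Our main result is the following.

\begin{theorem}
\label{thm:main}
There is an $(\eps,\delta)$-private algorithm, running in time polynomial in $n$, $d$, $L$, $1/\eta$ and $\log(1/\delta)$, with the following property. If the data have margin $\rho$, then with probability at least $1-\eta$ it returns a classifier that misclassifies
\[
O\left(\frac{dL\chi^{13}}{\eps}\right)
\]
of the $n$ records.
\end{theorem}

The factor $d/\eps$ is necessary. This follows from the usual group privacy argument, which we include for completeness.

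\begin{theorem}
\label{thm:lower}
Let $d\geq2$, $\delta\le\eps/10$ and $n\geq d\lfloor 1/\eps\rfloor$. For every $(\eps,\delta)$-private algorithm that returns a classifier, there is a dataset with margin $d^{-1/2}$ on which the expected number of errors is at least $(d-1)\lfloor1/\eps\rfloor/8$.
\end{theorem}

Thus for $d^{-O(1)}\le\rho\le d^{-1/2}$, and $n$ and $\delta$ as in Theorem~\ref{thm:lower}, the optimal number of errors is $d/\eps$ up to logarithmic factors, with or without a restriction to polynomial time.

\section{Bayesian model}
\label{model}

The algorithm maintains a set $A$ of \emph{active} records. Each $i\in A$ has an offset $t_i>0$ and a width $s_i\geq t_i$. Consider the penalized objective
\begin{equation}
\psi(\w)=\sum_{i\in A}\left(1-\frac{t_i+\av_i^T\w}{s_i}\right)^2+\|\w\|^2 .
\label{obj}
\end{equation}
The width $s_i$ is a target for the shifted distance $t_i+\av_i^T\w$, and deviations are measured relative to that target. Let $\bv_i=\av_i/s_i$ and $c_i=1-t_i/s_i\in[0,1)$. The posterior density proportional to $e^{-\psi(\w)/2}$ is that of $N(\bmu,\Hm^{-1})$, where
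\begin{equation}
\Hm=\I+\sum_{i\in A}\bv_i\bv_i^T,\qquad \bmu=\Hm^{-1}\sum_{i\in A}c_i\bv_i .
\label{post}
\end{equation}
The \emph{residuals} are $r_i=c_i-\bv_i^T\bmu$. Since $\bmu$ minimizes $\psi$ and $\psi(\mathbf 0)\le n$,
\begin{equation}
\bmu=\sum_{i\in A}r_i\bv_i,\qquad \|\bmu\|^2+\sum_{i\in A}r_i^2\le n .
\label{mode}
\end{equation}

\subsection{Prior distribution of $\w$}

A record with $s_i=t_i$ contributes the factor $\exp\{-(\x_i^T\w)^2/(2s_i^2)\}$, which does not involve its label. Such factors, together with $e^{-\|\w\|^2/2}$, form a prior that depends on the design. In each fit only a working subset of the records will use their labels. The others enter through this prior, which keeps $\w$ small in the directions that they occupy.

\subsection{Influence of one record}

For $\kappa\in(0,1]$ and $i,k\in A$ define
\[
\Pi_{ik}(\kappa)=\bv_i^T\Big(\kappa^{-1}\I+\sum_{l\in A}\bv_l\bv_l^T\Big)^{-1}\bv_k,\qquad \sigma_i(\kappa)=\Pi_{ii}(\kappa).
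\]
We call $\sigma_i(\kappa)$ the \emph{leverage} of record $i$ under the penalty $1/\kappa$. The argument is $\kappa=1$ unless another value is in use. The following facts are standard in regression diagnostics.

\begin{lemma}
\label{lem:influence}
For every $\kappa$ we have $\Pi_{ik}^2\le\sigma_i\sigma_k$, $\sum_k\Pi_{ik}^2\le\sigma_i$ and $\sum_i\sigma_i\le d$. The leverage $\sigma_i(\kappa)$ is nondecreasing in $\kappa$, and is at most $\min\{\kappa\|\bv_i\|^2,\,2\sigma_i(\kappa/2)\}$. If primes denote values computed after deleting record $j$, then
\begin{equation}
\Pi'_{ik}=\Pi_{ik}+\frac{\Pi_{ij}\Pi_{jk}}{1-\sigma_j}\quad\text{for every }\kappa,
\qquad r_i'=r_i+\frac{\Pi_{ij}r_j}{1-\sigma_j}\quad\text{for }\kappa=1.
\label{loo}
\end{equation}
\end{lemma}

\subsection{Link function for decisions}

Decisions that depend on the hidden posterior are randomized through a logistic link with slope $\beta\geq2$. A \emph{test} of a number $z$ uses fresh randomness and \emph{fires} with probability
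\[
\{1+e^{-\beta(z-2)}\}^{-1}.
\]
The test is \emph{inaccurate} if it fires when $z\le1$, or fails to fire when $z\geq3$. Otherwise it is \emph{accurate}. Each test is inaccurate with probability at most $e^{-\beta}$.

\section{Posterior simulation}
\label{simulation}

A draw from \eqref{post} is safe to release only if no record has a large leverage or residual. The steps that enforce this also leak information. We therefore give each record an account $C_i$, which starts at $0$ and is never reset. To \emph{charge for record $i$} means to add $\sigma_i$ to $C_i$, and to add $\Pi_{ik}^2$ to $C_k$ for every other active $k$. The constants $\tau,\nu,\Gamma,J$ and $\bar M$ used below are specified in Section~\ref{guarantees}.

\subsection{Cleaning}

A \emph{pass} performs the following tests in order, taking the active records by increasing index.
\begin{enumerate}
\item Test $C_i/\tau$ for each active $i$.
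\item For $\kappa=2^{-J},2^{-J+1},\ldots,1$, test $\sigma_i(\kappa)/\tau$ for each active $i$.
\item For $\gamma=2^{-J},2^{-J+1},\ldots,1$, test $12\gamma|r_i|$ for each active $i$.
\end{enumerate}
The pass ends as soon as a test fires. If this happens for record $i$ in step 2 or 3, we charge for $i$, using the current $\kappa$ in step 2 and $\kappa=1$ in step 3. Whichever step fired, record $i$ is then \emph{removed} permanently from $A$. To \emph{clean} is to repeat passes until one is completed with no firing.

Removing some records can make the leverages and residuals of others very large. This is why every pass restarts from small $\kappa$ and $\gamma$: it then stops before it reaches a level at which one record could dominate.

\subsection{Inference for the widths}

A \emph{run} has a scale $U\in(0,1]$ and a probability $p_i$ for each active record. Let $t=U/\Gamma$.
\begin{enumerate}
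\item[(a)] Put each active $i$ in the working set $S$ independently with probability $p_i$. Set $s_i=t_i=t$ for $i\in S$, and $s_i=t_i=U$ for the other active records.
\item[(b)] Draw $M$ uniformly from $\{1,\ldots,\bar M\}$. Repeat $M$ times: clean, and then widen. To \emph{widen}, test $4-r_i/\nu$ for all active $i$ with $s_i<U$, and charge for each $i$ whose test fires. Then multiply the widths of these records by $1+\nu$.
\item[(c)] Clean, release one draw $\w\sim N(\bmu,\Hm^{-1})$, and add $\sigma_k$ to $C_k$ for each active $k$.
\end{enumerate}

\subsection{Privacy and accuracy}
\label{guarantees}

A \emph{schedule} starts from an active set $A_0\subseteq\{1,\ldots,n\}$ and performs $T$ runs with fixed scales $1=U_1\geq\cdots\geq U_T$. Between runs a record may be \emph{retired}, which makes it inactive. The probabilities $p_i$ and the retirement of record $i$ may depend only on $(\x_i,y_i)$ and on the draws released so far. Given $0<\nu\le1/200$ and $\Gamma\geq2n$, set
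\begin{equation}
\begin{gathered}
\bar M=\left\lceil\frac{12nT\log\Gamma}{\nu\eta}\right\rceil,\qquad
\tau=\frac{\nu^2}{30\beta^4},\qquad
J=\left\lceil\log_2\frac{\Gamma^2}{\tau U_T^2}\right\rceil,\\
N=n(2J+4)\{n+T(\bar M+1)\},
\end{gathered}
\label{constants}
\end{equation}
where $\beta$ is the smallest integer $\beta\geq2$ with $e^\beta\geq8N/\min(\delta,\eta)$. Such an integer exists because $N$ grows only logarithmically with $\beta$. Each pass either removes a record or ends a cleaning, so a schedule performs at most $N$ tests.

Theorem~\ref{thm:privacy} shows that adding a record cannot make any outcome much more likely.

\begin{theorem}
\label{thm:privacy}
Fix any data, any schedule and any $j\in A_0$. Let $P$ and $P'$ be the distributions of the released draws when the schedule starts from $A_0$ and from $A_0\setminus\{j\}$, respectively. Then $P(E)\le e^6\beta\,P'(E)+\delta$ for every event $E$.
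\end{theorem}

Theorem~\ref{thm:run} shows that each draw nearly satisfies the working constraints, that the posterior stays diffuse relative to a separating vector, and that few records are removed.

\begin{theorem}
\label{thm:run}
With probability at least $1-\eta/2$, a schedule has all of the following properties.
\begin{enumerate}
\item[(i)] At each release, every active $i\in S$ satisfies $t+\av_i^T\w\geq s_i/2$.
\item[(ii)] At each release, $\|\w_*\|_{\Hm}\le3n/\nu$ for every unit vector $\w_*$ that satisfies $0\le\av_i^T\w_*\le U$ for all active $i$.
\item[(iii)] The total number $K$ of removed records satisfies
\[
K\le27000\,\nu\log\Gamma\sum_{u=1}^T|S_u|+\frac{3D}{\nu\tau},
\]
where $S_u$ is the working set of run $u$ and
\[
D=d\{\log(n+1)+2\log(1/U_T)+2T\log(2\Gamma)\}.
\]
\end{enumerate}
\end{theorem}

\section{Combining posterior draws}
\label{combine}

The learner first subsamples the data, which turns Theorem~\ref{thm:privacy} into differential privacy. It then works through $L$ phases. Phase $\ell$ has scale $U=2^{1-\ell}$ and threshold $t^{(\ell)}=U/\Gamma$, and consists of an odd number $R$ of runs. Whenever a draw gives a record a score $\av_i^T\w<-t^{(\ell)}$, the probability $p_i$ is doubled. Let $h_\ell(\x)$ be the median of $\x^T\w$ over the $R$ draws of phase $\ell$. The classifier is
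\begin{equation}
f(\x)=\operatorname{sign}h_\ell(\x)\quad\text{for the first $\ell$ with }|h_\ell(\x)|>t^{(\ell)},
\label{classifier}
\end{equation}
and $f(\x)=1$ if there is no such $\ell$.

Property (i) and the reweighting ensure that a phase labels no active record wrongly. Property (ii) ensures that any active record that it leaves unlabeled has $\av_i^T\w_*\le U/2$, so the scale can be halved. Each phase costs $\tilde O(d)$ removals on average.

\section{Extensions}
\label{extensions}

\subsection{Population error}

The classifier \eqref{classifier} has only $\tilde O(dL)$ parameters, and so Theorem~\ref{thm:main} extends to new observations.

\begin{corollary}
\label{cor:pac}
Suppose that the records are independent draws from a distribution under which $y\x^T\w_*\geq\rho$ almost surely, for a unit vector $\w_*$. With probability at least $1-2\eta$, the classifier of Theorem~\ref{thm:main} has population error $O(dL\chi^{13}/(\eps n))$. For any distribution on $\{-X,\ldots,X\}^d$ labeled by an affine halfspace, the same bound holds with $L=O(d\log(2dX))$.
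\end{corollary}

\subsection{A single halfspace}

Some applications call for one coefficient vector. A schedule with one run, in which every record uses its label, provides one.

\begin{theorem}
\label{thm:proper}
There is an absolute constant $c_0\geq1$ such that the following holds whenever $\alpha\in(0,1)$ and $n\geq c_0\,dL^4\chi^9/(\alpha^4\eps)$. There is an $(\eps,\delta)$-private algorithm, with running time as in Theorem~\ref{thm:main}, that returns a vector $\w$. If the data have margin $\rho$, then with probability at least $1-\eta$ all but $\alpha n$ records satisfy $\av_i^T\w>0$.
\end{theorem}

\section{Discussion}

For separable data, the accuracy of the exponential mechanism can be attained in polynomial time, up to logarithmic factors and under approximate privacy. The result is theoretical. We have not tried to reduce the constants or the power of $\chi$, and the algorithm is not practical as stated.

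Three questions remain. First, we do not know whether the bound of Theorem~\ref{thm:main} can be attained efficiently by a single halfspace, as private linear programming would require; Theorem~\ref{thm:proper} is weaker in $\alpha$ and $L$. Second, our analysis needs $\delta>0$. Third, we have not determined the best dependence on $\rho$. The inefficient learners of \citet{beimel2019} and \citet{kaplan2020} show that it can be far below logarithmic if a higher power of $d$ is allowed.

\appendix

\section{Proofs}
\label{proofs}

\subsection{Preliminary results}

\begin{proof}[Proof of Lemma~\ref{lem:influence}]
Write $\mathbf B=\sum_{l\in A}\bv_l\bv_l^T$ and $\Hm_\kappa=\kappa^{-1}\I+\mathbf B$. The first inequality is Cauchy--Schwarz. Since $\mathbf B\preceq\Hm_\kappa$, we have $\sum_k\Pi_{ik}^2=\bv_i^T\Hm_\kappa^{-1}\mathbf B\Hm_\kappa^{-1}\bv_i\le\sigma_i$ and $\sum_i\sigma_i=\operatorname{tr}(\Hm_\kappa^{-1}\mathbf B)\le d$. The claims about $\kappa$ hold because $\Hm_\kappa$ decreases with $\kappa$, $\Hm_\kappa\succeq\kappa^{-1}\I$, and $\Hm_\kappa\succeq\Hm_{\kappa/2}/2$. The first identity in \eqref{loo} is the Sherman--Morrison formula. For the second, \eqref{post} gives $\Hm'(\bmu-\bmu')=r_j\bv_j$, and $(\Hm')^{-1}\bv_j=\Hm^{-1}\bv_j/(1-\sigma_j)$.
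\end{proof}

\begin{lemma}
\label{lem:safe}
As long as all earlier tests have been accurate, the following hold.
\begin{enumerate}
\item[(a)] In steps 2 and 3 of a pass, $\sigma_k\le6\tau$ for all active $k$, at the $\kappa$ in use.
\item[(b)] In step 3 of a pass, $\gamma|r_k|\le1/2$ for all active $k$.
\item[(c)] At a widening or a release, $\sigma_k<3\tau$ and $|r_k|<1/4$ for all active $k$.
\item[(d)] No account exceeds $9\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
All widths are at least $U_T/\Gamma$, so $\sigma_k(2^{-J})\le\tau$. A later value of $\kappa$ is reached only if no test fired at $\kappa/2$, and then $\sigma_k(\kappa)\le2\sigma_k(\kappa/2)<6\tau$. Step 3 is reached only if $\sigma_k(1)<3\tau$ for all $k$. This proves (a). By \eqref{mode}, $2^{-J}|r_k|\le\sqrt n/\Gamma^2\le1/2$. A later value of $\gamma$ is reached only if $12(\gamma/2)|r_k|<3$ for all $k$, which proves (b). Part (c) holds because a pass with no firing has just been completed.

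Accounts increase at a removal in step 2 or 3, at a widening, or at a release. Each of these follows a completed step 1, with no increase in between, so that all active accounts are below $3\tau$. The increase of $C_k$ is at most $6\tau$ at a removal, at most $\sigma_k+\sum_i\Pi_{ik}^2\le2\sigma_k<6\tau$ at a widening, and less than $3\tau$ at a release. This proves (d).
\end{proof}

The next lemma bounds log likelihood ratios. In part (a), only a test that fires incurs a cost.

\begin{lemma}
\label{lem:llr}
(a) Let $B$ be a Bernoulli variable with log odds $\theta$, and let $\Lambda$ be the log ratio of its likelihood to that under log odds $\theta-\Delta$. If $\beta|\Delta|\le1/3$, then
\[
\mathbb E\exp(\beta\Lambda-3\beta^2\Delta^2B)\le1 .
\]
(b) Let $\w\sim N(\bmu,\Hm^{-1})$, and let $\Lambda$ be the log ratio of its density to the posterior density without record $j$. If $\sigma_j\le1/2$ and $|r_j|\le1$, then $\mathbb E\exp(\beta\Lambda-3\beta^2\sigma_j)\le1$.
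\end{lemma}

\begin{proof}
(a) Let $\phi=\mathbb EB$ and $y=\beta\Delta$. Then $\Lambda=\Delta B+\log\{1+\phi(e^{-\Delta}-1)\}$. Using $\log(1+x)\le x$ and $e^{-\Delta}-1\le-\Delta+\Delta^2$, the logarithm of the expectation is at most
\[
\phi\{e^{y-3y^2}-1+\beta(e^{-\Delta}-1)\}\le\phi\{e^{y-3y^2}-(1+y-y^2)\}.
\]
The number $x=y-y^2$ satisfies $|x|\le4|y|/3<1/2$, so $\log(1+x)\geq x-x^2\geq y-3y^2$. The right side is therefore at most $0$.

(b) Let $g=(c_j-\bv_j^T\w)^2/2$, so that $\Lambda=-g+\log\mathbb Ee^{g}$. Since $c_j-\bv_j^T\w\sim N(r_j,\sigma_j)$,
\[
\log\mathbb Ee^{xg}=-\tfrac12\log(1-x\sigma_j)+\frac{xr_j^2}{2(1-x\sigma_j)}\qquad\text{for }x\le1 .
\]
Using this with $x=1$ and $x=-\beta$,
\begin{align*}
\log\mathbb Ee^{\beta\Lambda}
&=\frac{-\beta\log(1-\sigma_j)-\log(1+\beta\sigma_j)}{2}
+\frac{\beta(1+\beta)r_j^2\sigma_j}{2(1-\sigma_j)(1+\beta\sigma_j)}\\
&\le\beta^2\sigma_j^2+2\beta^2\sigma_j\le3\beta^2\sigma_j.\qedhere
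\end{align*}
\end{proof}

\begin{lemma}
\label{lem:sampling}
Let $S$ contain each index $i$ independently with probability $p_i$, and let $\mathcal F$ be a fixed family of index sets. Each of the following holds with probability at least $1-e^{-\beta}$:
\[
|S|\le2\sum_ip_i+\beta;\qquad
\sum_{i\in F}p_i\le2|S\cap F|+2(\log|\mathcal F|+\beta)\ \text{ for all }F\in\mathcal F .
\]
\end{lemma}

\begin{proof}
We have $\mathbb Ee^{|S|}\le\exp(2\sum_ip_i)$ and $\mathbb Ee^{-|S\cap F|}\le\exp(-\frac12\sum_{i\in F}p_i)$. Apply Markov's inequality and a union bound.
\end{proof}

We also use two classical facts. By Ville's inequality, a nonnegative supermartingale that starts at $1$ ever reaches $e^\beta$ with probability at most $e^{-\beta}$. By Sauer's lemma, open affine halfspaces cut out at most $(n+1)^{d+1}$ subsets of $n$ points in $\mathbb R^d$.

\subsection{Proof of Theorem~\ref{thm:privacy}}

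The \emph{history} of a schedule lists all of its random choices: working sets, values of $M$, test outcomes and released draws. Let $\mathbb P$ be its law when we start from $A_0$. Given a history, delete all choices that concern $j$, and delete entirely the pass that removes $j$, if there is one. What remains is a history for the schedule started from $A_0\setminus\{j\}$, which we call the \emph{shadow}. Every $i\neq j$ has the same status, width and offset in the history and in its shadow. We write primes for the leverages, residuals and accounts of the shadow. The identities \eqref{loo} apply while $j$ is active. Afterwards only the accounts differ.

For a test of $z$ that concerns a record $i\neq j$, let $z'$ be the shadow value and put $\Delta=\beta(z-z')$. Let $V$ be the running sum of $\Delta^2$ over such tests that fire, plus the sum of $\sigma_j$ over the releases at which $j$ is active.

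\medskip\noindent\emph{Step 1: bounding $\Delta$ and $V$.} We claim that, as long as all earlier tests have been accurate,
\begin{equation}
|\Delta|\le\frac{\beta\sqrt\tau}{\nu},\qquad V\le\frac{10\beta^2\tau}{\nu^2}.
\label{budget}
\end{equation}
We use Lemma~\ref{lem:safe} throughout. In particular, $(1-\sigma_j)^{-2}\le2$.

Consider first a test of $i$ in step 2, in step 3, or at a widening. If $j$ is inactive then $\Delta=0$. Otherwise \eqref{loo} shows that $|z-z'|$ is at most
\[
\frac{2\Pi_{ij}^2}{\tau}\le12|\Pi_{ij}|,\qquad
24\gamma|r_j\Pi_{ij}|\le12|\Pi_{ij}|,\qquad
\frac{2|r_j\Pi_{ij}|}{\nu}\le\frac{|\Pi_{ij}|}{\nu},
\]
respectively. Hence $|\Delta|\le\beta|\Pi_{ij}|/\nu\le6\beta\tau/\nu\le\beta\sqrt\tau/\nu$. If the test fires, $\Pi_{ij}^2$ is added to $C_j$, and a release adds $\sigma_j$ to $C_j$. Since $C_j\le9\tau$, these tests and the releases contribute at most $9\beta^2\tau/\nu^2$ to $V$.

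It remains to treat step 1. For $k\neq j$ write
\[
C_k=o_k+\|\uv_k\|^2,\qquad C_k'=\|\uv_k'\|^2 .
\]
Here $o_k$ is the total added to $C_k$ by charges for $j$. The vector $\uv_k$ has an entry $\Pi_{ik}$ for each charge for a record $i\notin\{j,k\}$, and an entry $\sqrt{\sigma_k}$ for each charge for $k$ and each release, made while $k$ is active. The vector $\uv_k'$ has the corresponding shadow entries.

Each charge for $j$ adds $\sigma_j$ to $C_j$, so these values of $\sigma_j$ sum to at most $9\tau$. By Lemma~\ref{lem:influence}, $\sum_ko_k\le9\tau$ and $o_k\le6\tau\cdot9\tau$. Thus $\sum_ko_k^2\le486\tau^3$.

Next let $\xi_k=\|\uv_k-\uv_k'\|^2$, which can increase only while $j$ is active. By \eqref{loo} and $\Pi_{jk}^2\le\sigma_j\sigma_k$,
\[
(\Pi_{ik}'-\Pi_{ik})^2\le2\Pi_{ij}^2\Pi_{jk}^2,\qquad
\big(\sqrt{\sigma_k'}-\sqrt{\sigma_k}\big)^2\le\tfrac12\sigma_j\Pi_{jk}^2 .
\]
So a charge for $i\neq j$ increases $\sum_k\xi_k$ by at most $3\sigma_j\Pi_{ij}^2$, and a release increases it by at most $\sigma_j^2/2$. In both cases this is at most $18\tau$ times the increase of $C_j$. Therefore $\sum_k\xi_k\le162\tau^2\le\tau$. As $\|\uv_k\|\le3\sqrt\tau$, it follows that
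\[
|C_k-C_k'|\le o_k+\sqrt{\xi_k}\big(2\|\uv_k\|+\sqrt{\xi_k}\big)\le o_k+7\sqrt{\tau\xi_k}.
\]
The right side is nondecreasing in time, and the sum of its squares over $k$ is at most
\[
2(486+49\cdot162)\tau^3=16848\tau^3\le\tau^3/\nu^2 .
\]
In step 1 we have $\Delta=\beta(C_k-C_k')/\tau$, and each $k$ fires there at most once. So these tests satisfy $|\Delta|\le\beta\sqrt\tau/\nu$, and they contribute at most $\beta^2\tau/\nu^2$ to $V$. This proves \eqref{budget}.

\medskip\noindent\emph{Step 2: the log likelihood ratio.} Let $\Lambda$ be the running sum of the log ratios of actual to shadow likelihoods, over all releases and all tests of records other than $j$. By \eqref{constants} and \eqref{budget}, $\beta|\Delta|\le1/3$ and $3\beta^2V\le1$. Lemma~\ref{lem:llr} shows that $\exp(\beta\Lambda-3\beta^2V)$, stopped after the first inaccurate test, is a supermartingale under $\mathbb P$. Apply Ville's inequality once from the start, and once from the stopping time at which $j$ is removed. Outside an event of probability $(N+2)e^{-\beta}$, all tests are accurate, $\Lambda\le1+1/\beta\le2$ at all times, and the increase of $\Lambda$ after the removal of $j$ is at most $2$. Let $\Lambda_0$ be the final sum with the pass that removes $j$ left out. Then $\Lambda_0\le4$ outside this event.

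\medskip\noindent\emph{Step 3: the removal of $j$.} Let $\pi_m$ be the probability under $\mathbb P$, given the history before pass $m$, that this pass removes $j$. Define a second law $\mathbb Q$ on histories as follows.
\begin{itemize}
\item With probability $\pi_m/\beta$, pass $m$ removes $j$, at a point drawn from the conditional law under $\mathbb P$. Otherwise no test of $j$ fires in pass $m$, and the other tests use their shadow probabilities.
\item At a widening, $j$ uses its actual probability and the other records use their shadow probabilities.
\item Releases are drawn from the shadow posterior. Working sets and values of $M$ are drawn as under $\mathbb P$.
\end{itemize}
A pass that removes $j$ leaves the shadow unchanged and is followed by a new pass. Hence under $\mathbb Q$ the shadow evolves exactly as the schedule started from $A_0\setminus\{j\}$, and the released draws have law $P'$.

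The pass that removes $j$ contributes the factor $\beta$ to $d\mathbb P/d\mathbb Q$. Any other pass contributes at most $(1-\pi_m/\beta)^{-1}\le e^{2\pi_m/\beta}$ times the likelihood ratio of its tests of other records. Therefore
\[
\frac{d\mathbb P}{d\mathbb Q}\le\beta\exp\Big(\Lambda_0+\frac2\beta\sum_m\pi_m\Big),
\]
where the sum is over the passes that do not remove $j$. Because $(1-\pi)e^\pi\le1$, the process
\[
\mathbf 1\{j\text{ is not removed in passes }1,\ldots,m\}\,\exp(\pi_1+\cdots+\pi_m)
\]
is a supermartingale under $\mathbb P$. So the sum exceeds $\beta$ with probability at most $e^{-\beta}$. We conclude that $d\mathbb P/d\mathbb Q\le e^6\beta$ outside an event of $\mathbb P$-probability $(N+3)e^{-\beta}\le\delta$, which proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:run}}

We first exclude three events. Some test is inaccurate with probability at most $Ne^{-\beta}\le\eta/8$. At a release, $\bv_i^T(\w-\bmu)\sim N(0,\sigma_i)$. Its absolute value exceeds $\sqrt{2\beta\sigma_i}$, for some release and some active $i$, with probability at most $nTe^{-\beta}\le\eta/8$.

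For the third event, note that in one run a record is widened at most
\begin{equation}
\lceil\log\Gamma/\log(1+\nu)\rceil\le2\nu^{-1}\log\Gamma
\label{widenings}
\end{equation}
times. Imagine that cleaning and widening alternate forever. Call $m$ \emph{busy} if a test fires in the $m$th widening or in the cleaning that follows it. At most $3n\nu^{-1}\log\Gamma$ values are busy, and $M$ is independent of this process. So $M$ is busy in some run with probability at most $3nT\log\Gamma/(\nu\bar M)\le\eta/4$. Assume from now on that none of the three events occurs.

\medskip\noindent\emph{Part (i).} By Lemma~\ref{lem:safe}(c),
\[
(t+\av_i^T\w)/s_i=1-r_i+\bv_i^T(\w-\bmu)\geq3/4-\sqrt{6\beta\tau}\geq1/2 .
\]

\noindent\emph{Part (ii).} Since $M$ is not busy, at the release every active $i$ with $s_i<U$ has $r_i>\nu$. Every active $i$ with $s_i\geq U$ has $0\le\bv_i^T\w_*\le1$ and $|r_i|<1/4$. By \eqref{mode},
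\[
\nu\sum_{i:s_i<U}\bv_i^T\w_*\le\bmu^T\w_*-\sum_{i:s_i\geq U}r_i\bv_i^T\w_*\le\sqrt n+n/4\le2n .
\]
All the $\bv_i^T\w_*$ are nonnegative, so $\|\w_*\|_{\Hm}\le1+\sum_i\bv_i^T\w_*\le1+n+2n/\nu\le3n/\nu$.

\medskip\noindent\emph{Part (iii).} Let $K_1$, $K_2$ and $K_3$ be the numbers of removals in steps 1, 2 and 3.

To bound $K_3$ we track $\min\psi$, which is nonnegative and equals $0$ at the start of each run. Removing $i$ lowers it by at least $r_i^2$, which exceeds $1/144$ for a removal in step 3. A record is widened only if $r_i<3\nu$. Widening changes its residual at the old mode from $r_i$ to $(r_i+\nu)/(1+\nu)$, so it raises $\min\psi$ by at most $(r_i+\nu)^2-r_i^2\le7\nu^2$. Only working records are widened. By \eqref{widenings},
\begin{equation}
K_3\le144\cdot14\,\nu\log\Gamma\sum_u|S_u| .
\label{K3}
\end{equation}

To bound $K_2$ we track $\log\det\Hm$, which never increases during a run. Let
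\[
G=\log\det\Big(\I+U^{-2}\sum_{i\in A}\av_i\av_i^T\Big)\geq0 .
\]
All widths lie in $[U/\Gamma,2U]$. Hence the decrease of $\log\det\Hm$ during a run is at most the decrease of $G$ plus $2d\log(2\Gamma)$. Initially $G\le d\log(n+1)$, and between runs $u$ and $u+1$ it increases by at most $2d\log(U_u/U_{u+1})$. So the decreases of $\log\det\Hm$ during runs sum to at most $D$.

A record removed in step 2 has $\sigma_i(1)\geq\sigma_i(\kappa)>\tau$, and its removal multiplies $\det\Hm$ by $1-\sigma_i(1)$. Thus $K_2\le D/\tau$. Widening a set $F$ subtracts $\{1-(1+\nu)^{-2}\}\sum_{i\in F}\bv_i\bv_i^T$ from $\Hm$, and the coefficient is at least $\nu$. By concavity this lowers $\log\det\Hm$ by at least $\nu\sum_{i\in F}\sigma_i$. So the leverages of widened records, summed over all widenings, total at most $D/\nu$.

Finally, a charge for $i$ adds at most $2\sigma_i$ to the sum of all accounts, and a release adds at most $d$. A record removed in step 1 has an account above $\tau$. Therefore
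\[
\tau K_1\le12\tau(K_2+K_3)+2D/\nu+Td .
\]
Since $Td\le D$ and $14\le1/\nu$, we obtain $K\le13K_3+3D/(\nu\tau)$. Combining this with \eqref{K3} proves (iii). \qed

\subsection{Proof of Theorem~\ref{thm:main}}

We use the algorithm and the constants of Appendix~\ref{alg}. They satisfy $R=O(\chi)$, $\log\Gamma=O(\chi)$, $\beta=O(\chi)$ and $1/\nu=O(\chi^2)$. There are at most $N$ tests, each needing a polynomial amount of linear algebra, which gives the running time.

\medskip\noindent\emph{Privacy.} Take two datasets that differ in record $j$, and condition on $A_0\setminus\{j\}$. When $j\notin A_0$, both datasets give the same output law $P'$. By Theorem~\ref{thm:privacy}, their conditional output laws satisfy
\[
P_1(E)\le(1-q+qe^6\beta)P'(E)+\delta,\qquad P_2(E)\geq(1-q)P'(E).
\]
Since $qe^6\beta/(1-q)\le\eps$, we get $P_1(E)\le e^\eps P_2(E)+\delta$. Averaging over $A_0\setminus\{j\}$ proves privacy.

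\medskip\noindent\emph{Events.} Now suppose that the data have margin $\rho$. Let $v=(d+1)\log(n+1)+\beta$ and $\zeta=6n/(\nu\Gamma)$. For run $u$, let $W_u$ be the sum of $p_i$ over the records that are active at its start. Let $F_u$ be the set of these records that have $\av_i^T\w<-t$ for the draw of that run. We assume the conclusions of Theorem~\ref{thm:run}, and also that
\begin{align}
&|\av_i^T\w|>\zeta\|\av_i\|_{\Hm^{-1}}&&\text{at each release, for each active }i,\label{anti}\\
&|S_u|\le2W_u+\beta,\quad\sum_{i\in F_u}p_i\le2|S_u\cap F_u|+2v&&\text{for each }u,\label{inner}\\
&q|F|\le2|A_0\cap F|+4Tv,\label{outer}
\end{align}
where $F$ is the set of all records misclassified by $f$.

The score $\av_i^T\w$ is normal with standard deviation $\|\av_i\|_{\Hm^{-1}}>0$, so \eqref{anti} fails with probability at most $nT\zeta\le\eta/4$. Display \eqref{inner} is Lemma~\ref{lem:sampling}, applied conditionally on the past to the family of all sets $\{i:\av_i^T\w<-t\}$. For \eqref{outer}, note that the labels given by \eqref{classifier} are determined by the sets $\{i:\x_i^T\w>t\}$ and $\{i:\x_i^T\w<-t\}$ for the $T$ draws. So $F$ belongs to a fixed family of at most $(n+1)^{2T(d+1)}$ sets, and Lemma~\ref{lem:sampling} applies again. The total probability of failure is at most $\eta/2+\eta/4+(2T+1)e^{-\beta}\le\eta$.

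\medskip\noindent\emph{Records of $A_0$ that are never removed are classified correctly.} Let $i$ be active after the last run of phase $\ell$. Once $m_i=\lceil\log_2n\rceil$ we have $p_i=1$, and Theorem~\ref{thm:run}(i) prevents $m_i$ from increasing further. So fewer than half of its $R$ scores are below $-t$, and their median $y_ih_\ell(\x_i)$ is at least $-t$. If $i$ is retired in this phase, then $|h_\ell(\x_i)|>t$, and hence $y_ih_\ell(\x_i)>t$. It was not retired earlier, so $f(\x_i)=y_i$.

We show by induction that all active records satisfy $\av_i^T\w_*\le U$ at the start of each phase. This holds for $U=1$. If $i$ is still active after the retirements of a phase, then its median score lies in $[-t,t]$, so $|\av_i^T\w|\le t$ for one of the draws. For that draw, \eqref{anti} and Theorem~\ref{thm:run}(ii) give
\[
\av_i^T\w_*\le\|\av_i\|_{\Hm^{-1}}\|\w_*\|_{\Hm}\le\frac t\zeta\cdot\frac{3n}\nu=\frac U2 .
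\]
This completes the induction. Since $2^{-L}<\rho$, no record is active after phase $L$. Thus every record of $A_0$ is either removed or correctly classified, and $|A_0\cap F|\le K$.

\medskip\noindent\emph{Counting removals.} Let $K^{(\ell)}$ be the number of removals in phase $\ell$. The first run of a phase has $W_u\le1$, and within a phase $W_{u+1}\le W_u+\sum_{i\in F_u}p_i$. By Theorem~\ref{thm:run}(i), every record of $S_u\cap F_u$ is removed in run $u$. So \eqref{inner} gives, for each run of phase $\ell$,
\[
W_u\le1+2K^{(\ell)}+2Rv,\qquad|S_u|\le4K^{(\ell)}+7Rv .
\]
Hence $\sum_u|S_u|\le R(4K+7Tv)$. Substituting in Theorem~\ref{thm:run}(iii), with $\nu R\log\Gamma=10^{-6}$,
\[
K\le0.027(4K+7Tv)+\frac{3D}{\nu\tau}.
\]
Now $Tv=O(dL\chi^2)$, $D=O(dL\chi^2)$ and $1/(\nu\tau)=30\beta^4/\nu^3=O(\chi^{10})$. It follows that $K=O(dL\chi^{12})$. Finally, \eqref{outer} and $1/q=O(\chi/\eps)$ give $|F|=O(dL\chi^{13}/\eps)$. \qed

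\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $m=\lfloor1/\eps\rfloor$, let $\ev_1,\ldots,\ev_d$ be the standard basis, and choose signs $z_1,\ldots,z_{d-1}$ uniformly at random. Take $m$ copies of $(\ev_k,z_k)$ for each $k<d$, and let all other records be $(\ev_d,1)$. These data have margin $d^{-1/2}$. Fix $k$ and the other signs, and let $p_+$ and $p_-$ be the probabilities of misclassifying $\ev_k$ when $z_k=1$ and $z_k=-1$. The two datasets differ in $m$ records, so applying the definition of privacy $m$ times gives
\[
1-p_+\le e\,p_-+em\delta\le e\,p_-+e/10 .
\]
Hence $(p_++p_-)/2\geq1/8$. Sum over the copies and over $k$, and fix signs for which the expected number of errors is at least its average.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pac}]
Suppose that a class of classifiers gives at most $\mathcal N$ labelings of any $2n$ points. The relative deviation bound of Vapnik and Chervonenkis \citep[Theorem 5.1]{boucheron2005} implies that, with probability at least $1-\eta$, each classifier in the class has population error at most twice its empirical error plus $4\log(4\mathcal N/\eta)/n$. For the classifiers \eqref{classifier} we have $\mathcal N\le(2n+1)^{2T(d+1)}$. The first claim now follows from Theorem~\ref{thm:main}.

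For the grid, append a coordinate equal to $1$ to each point. The system $y\x^T\w\geq1$ over all grid points is feasible and has rank $d+1$, so its solution set has a vertex. By Cramer's rule, the coordinates of this vertex are at most $(d+1)!\,X^{d+1}$ in absolute value. After scaling the points into the unit ball, the margin is therefore at least $(2dX)^{-O(d)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
Let $\Gamma\geq2n$ be the smallest power of two for which $\nu=\alpha/(10^6\log\Gamma)$ satisfies $\nu\Gamma>6n/\rho$. Subsample as in Appendix~\ref{alg}, perform one run with $U=1$ and all $p_i=1$, and return its draw. Privacy follows exactly as for Theorem~\ref{thm:main}. The assumption on $n$ gives $\alpha\geq1/n$, so $\log\Gamma=O(L\chi)$ and $\beta=O(\chi)$.

Assume the conclusions of Theorem~\ref{thm:run}, and both conclusions of Lemma~\ref{lem:sampling} for $A_0$ and the sets $\{i:\av_i^T\w\le0\}$. Together they hold with probability at least $1-\eta$. If $i$ is active at the release, then (ii) gives $\rho/s_i\le\bv_i^T\w_*\le3n/\nu$. Thus $s_i>2t$, and (i) gives $\av_i^T\w>0$. By (iii),
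\[
K\le0.027\alpha(2qn+\beta)+O(d\beta^4\log^4\Gamma/\alpha^3).
\]
With $v$ as in the proof of Theorem~\ref{thm:main}, the number of errors among all records is at most
\[
(2K+2v)/q\le0.108\,\alpha n+O\{dL^4\chi^9/(\alpha^3\eps)\}.
\]
This is at most $\alpha n$ when $c_0$ is large enough.
\end{proof}

\section{Algorithm}
\label{alg}

This appendix lists the learner of Theorem~\ref{thm:main}. Set $R=2\lceil\log_2n\rceil+1$ and $T=LR$. Let $\Gamma\geq2n$ be the smallest power of two for which
\[
\nu=\frac{1}{10^6R\log\Gamma}\qquad\text{satisfies}\qquad\nu\Gamma\geq\frac{24n^2T}{\eta}.
\]
Define $\bar M$, $\tau$, $J$ and $\beta$ as in Section~\ref{guarantees}, with $U_T=2^{1-L}$, and let $q=\eps/(2e^6\beta)$.

\begin{enumerate}
\item Put each record in $A_0$ independently with probability $q$. Set $A=A_0$ and set all accounts to $0$.
\item For $\ell=1,\ldots,L$:
\begin{enumerate}
\item Set $U=2^{1-\ell}$, $t=t^{(\ell)}=U/\Gamma$, and $m_i=0$ for each active $i$.
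\item Repeat $R$ times: perform a run with scale $U$ and $p_i=\min(1,2^{m_i}/n)$, and then increase $m_i$ by one for each active $i$ whose score under the released draw satisfies $\av_i^T\w<-t$.
\item Let $h_\ell(\x)$ be the median of $\x^T\w$ over these $R$ draws. Retire each active $i$ with $|h_\ell(\x_i)|>t$.
\end{enumerate}
\item Return the classifier \eqref{classifier}.
\end{enumerate}
The classifier depends on the data only through the $T$ draws. The active sets, widths, accounts and test outcomes are never released.

\begin{thebibliography}{99}\small

\bibitem[Beimel et~al.(2019)]{beimel2019}
A.~Beimel, S.~Moran, K.~Nissim and U.~Stemmer. Private center points and learning of halfspaces. In \emph{COLT}, 2019.

\bibitem[Blum et~al.(1998)]{blum1998}
A.~Blum, A.~Frieze, R.~Kannan and S.~Vempala. A polynomial-time algorithm for learning noisy linear threshold functions. \emph{Algorithmica}, 22, 1998.

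\bibitem[Boucheron et~al.(2005)]{boucheron2005}
S.~Boucheron, O.~Bousquet and G.~Lugosi. Theory of classification: a survey of some recent advances. \emph{ESAIM: Probability and Statistics}, 9, 2005.

\bibitem[Brown et~al.(2023)]{brown2023}
G.~Brown, S.~Hopkins and A.~Smith. Fast, sample-efficient, affine-invariant private mean and covariance estimation for subgaussian distributions. In \emph{COLT}, 2023.

\bibitem[Brown et~al.(2024)]{brown2024}
G.~Brown, J.~Hayase, S.~Hopkins, W.~Kong, X.~Liu, S.~Oh, J.~C. Perdomo and A.~Smith. Insufficient statistics perturbation: stable estimators for private least squares. In \emph{COLT}, 2024.

\bibitem[Chubanov(2015)]{chubanov2015}
S.~Chubanov. A polynomial projection algorithm for linear feasibility problems. \emph{Mathematical Programming}, 153, 2015.

\bibitem[Clarkson(1995)]{clarkson1995}
K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{Journal of the ACM}, 42, 1995.

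\bibitem[Cohen and Lyu(2023)]{cohen2023}
E.~Cohen and X.~Lyu. The target-charging technique for privacy analysis across interactive computations. In \emph{NeurIPS}, 2023.

\bibitem[Dwork et~al.(2006)]{dwork2006}
C.~Dwork, F.~McSherry, K.~Nissim and A.~Smith. Calibrating noise to sensitivity in private data analysis. In \emph{TCC}, 2006.

\bibitem[Ene et~al.(2025)]{ene2025}
A.~Ene, H.~L. Nguyen, T.~D. Nguyen and A.~Vladu. Solving linear programs with differential privacy. In \emph{APPROX/RANDOM}, 2025.

\bibitem[Feldman and Zrnic(2021)]{feldman2021}
V.~Feldman and T.~Zrnic. Individual privacy accounting via a R\'enyi filter. In \emph{NeurIPS}, 2021.

\bibitem[Ghazi et~al.(2024)]{ghazi2024}
B.~Ghazi, P.~Kamath, R.~Kumar, P.~Manurangsi and A.~Sealfon. Individualized privacy accounting via subsampling with applications in combinatorial optimization. In \emph{ICML}, 2024.

\bibitem[Gupta et~al.(2010)]{gupta2010}
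A.~Gupta, K.~Ligett, F.~McSherry, A.~Roth and K.~Talwar. Differentially private combinatorial optimization. In \emph{SODA}, 2010.

\bibitem[Ho and Kashyap(1965)]{ho1965}
Y.-C. Ho and R.~L. Kashyap. An algorithm for linear inequalities and its applications. \emph{IEEE Transactions on Electronic Computers}, 14, 1965.

\bibitem[Kaplan et~al.(2020)]{kaplan2020}
H.~Kaplan, Y.~Mansour, U.~Stemmer and E.~Tsfadia. Private learning of halfspaces: simplifying the construction and reducing the sample complexity. In \emph{NeurIPS}, 2020.

\bibitem[Kaplan et~al.(2021)]{kaplan2021}
H.~Kaplan, Y.~Mansour and U.~Stemmer. The sparse vector technique, revisited. In \emph{COLT}, 2021.

\bibitem[Kaplan et~al.(2025)]{kaplan2025}
H.~Kaplan, Y.~Mansour, S.~Moran, U.~Stemmer and N.~Tur. On differentially private linear algebra. In \emph{STOC}, 2025.

\bibitem[Kasiviswanathan et~al.(2011)]{klnrs2011}
S.~P. Kasiviswanathan, H.~K. Lee, K.~Nissim, S.~Raskhodnikova and A.~Smith. What can we learn privately? \emph{SIAM Journal on Computing}, 40, 2011.

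\bibitem[Kuditipudi et~al.(2023)]{kuditipudi2023}
R.~Kuditipudi, J.~Duchi and S.~Haque. A pretty fast algorithm for adaptive private mean estimation. In \emph{COLT}, 2023.

\bibitem[Lock(2020)]{lock2020}
E.~F. Lock. Bayesian distance weighted discrimination. arXiv:2010.03111, 2020.

\bibitem[Marron et~al.(2007)]{marron2007}
J.~S. Marron, M.~J. Todd and J.~Ahn. Distance-weighted discrimination. \emph{Journal of the American Statistical Association}, 102, 2007.

\bibitem[McSherry and Talwar(2007)]{mcsherry2007}
F.~McSherry and K.~Talwar. Mechanism design via differential privacy. In \emph{FOCS}, 2007.

\bibitem[Nguyen et~al.(2020)]{nguyen2020}
H.~L. Nguyen, J.~Ullman and L.~Zakynthinou. Efficient private algorithms for learning large-margin halfspaces. In \emph{ALT}, 2020.

\bibitem[Wang et~al.(2015)]{wang2015}
Y.-X. Wang, S.~Fienberg and A.~Smola. Privacy for free: posterior sampling and stochastic gradient Monte Carlo. In \emph{ICML}, 2015.

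\end{thebibliography}

\end{document}
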